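\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand\g{\mathfrak{g}}
\newcommand\ft{\mathfrak{t}}
\newcommand\C{\mathbb{C}}
\newcommand\vac{\mathbf{1}}
\newcommand\V{\mathbb{V}}
\newcommand\W{\mathcal{W}}
\newcommand\A{\mathcal{A}}
\newcommand\K{\mathcal{K}}
\newcommand\tr{\operatorname{tr}}
\newcommand\ad{\operatorname{ad}}
\newcommand\End{\operatorname{End}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\SL{\operatorname{SL}}
\newcommand\Sym{\operatorname{Sym}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\title[Theta functions and coverings]{Non-abelian theta functions and coverings of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a simply connected simple group of type $A$, $D$ or $E$, and let $X$ be any smooth projective curve of genus $g\geq 2$. We prove that the non-abelian theta functions of level $k$ for $G$ on $X$ are spanned by pull-backs of the level one theta functions on the $k$-sheeted coverings of $X$. For $\SL(r)$ this recovers strange duality. For $E_6$, $E_7$ and $E_8$ it gives a geometric spanning set at every level.
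\end{abstract}
\maketitle

\section{Introduction}
Let $X$ be a connected smooth projective complex curve of genus $g\geq 2$, and $G$ a simply connected simple group. The Picard group of the stack $\mathcal M_G(X)$ of principal $G$-bundles on $X$ has a positive generator $\mathcal L$. Put
$$V_k(X)=H^0(\mathcal M_G(X),\mathcal L^k).$$
This is the space of non-abelian theta functions of level $k$. The Verlinde formula gives its dimension, but does not say how to construct its elements.

For $G=\SL(r)$, a vector bundle $F$ of rank $k$ and degree $k(g-1)$ defines a section $\Theta_F\in V_k(X)$, which vanishes at $E$ when $h^0(E\otimes F)\neq0$. Strange duality amounts to the assertion that these sections span $V_k(X)$. The following is known.
\begin{itemize}
\item For $\SL(r)$ the assertion was proved for $k=1$ in \cite{BNR}, for generic $X$ by Belkale \cite{B1}, and for every $X$ by Marian and Oprea \cite{MO} and by Belkale \cite{B2}.
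\item The symplectic analogue is a theorem of Abe \cite{Abe} and Belkale \cite{B2}.
\item For odd orthogonal groups the natural duality map need not be an isomorphism \cite{MW}.
\item For exceptional groups there are dualities at level one \cite{BP,Mu}.
\end{itemize}
The constructions in higher level twist a standard representation by a bundle for a second classical group. The group $E_8$ has no such partner, and its representations yield determinants only at levels divisible by $60$.

There is a source of sections which exists for every group. If $\pi:Y\to X$ is a covering of degree $k$ by a connected smooth curve, then $E\mapsto\pi^*E$ induces a map, well defined up to a scalar,
\begin{equation}\tag{$\dagger$}
\pi^*:V_1(Y)\longrightarrow V_k(X).
\end{equation}
Call $\pi$ \emph{simple} if it is simply branched and its monodromy group is $S_k$.

\begin{theorem}\label{main}
Let $G$ be of type $A$, $D$ or $E$, and let $k\geq2$. For every $X$, the images of $(\dagger)$ for the simple coverings $\pi$ of degree $k$ span $V_k(X)$. If $b$ is even and sufficiently large, those with exactly $b$ branch points suffice.
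\end{theorem}

So for simply laced groups the theory at level one, taken over all curves, determines the theta functions of every level. For $E_8$ the space $V_1(Y)$ is a line, and $\mathcal M_G(Y)$ carries a canonical theta divisor $\{\theta_Y=0\}$; see \cite{BP,F2}. These divisors now account for everything.

\begin{corollary}\label{e8}
Let $G=E_8$, $k\geq 2$ and $N=\dim V_k(X)$. If $b$ is even and sufficiently large, and $\pi_i:Y_i\to X$, $1\leq i\leq N$, are general simple coverings of degree $k$ with $b$ branch points, then $\pi_1^*\theta_{Y_1},\dots,\pi_N^*\theta_{Y_N}$ is a basis of $V_k(X)$.
\end{corollary}

For example $N=2^{g-1}(2^g+1)$ when $k=2$, while the products of level one sections on $X$ span only a line. In type $A$ we obtain a new proof of the theorem of Belkale and Marian--Oprea.

\begin{corollary}\label{sd}
For $G=\SL(r)$, the sections $\Theta_F$ with $F$ semi-stable span $V_k(X)$.
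\end{corollary}

Theorem \ref{main} embeds $V_k(X)^*$ in the sections of a bundle on a Hurwitz space, with fibres $V_1(Y)^*$. We do not describe the image, and our bound on $b$ is not effective. Groups which are not simply laced are not treated.

\subsection{The main idea}
Start from $k$ disjoint copies of $X$. This covering only gives products of $k$ level one theta functions. Now glue two sheets together over a point of $X$ and smooth the node. To first order, the effect on theta functions is to insert a Goddard--Kent--Olive Virasoro field \cite{GKO}. Gluing over two nearby points inserts further fields. All these insertions can be iterated, so they form a vertex algebra $\A$.

We show that $\A$ contains the coset algebras $W_\ell$ which govern the passage from levels $\ell$ and $1$ to level $\ell+1$. By a theorem of Arakawa, Creutzig and Linshaw \cite{ACL}, the generators of $W_\ell$ correspond to the basic invariants of $G$. Our fields give explicit invariant polynomials, and it remains to see that a few of these are indecomposable. A degeneration of $X$ then shows that insertions from $W_\ell$ produce all theta functions of level $\ell+1$.

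Several ideas have precedents. The passage from a degenerate curve to all smooth curves follows Belkale \cite{B2}. Lemma \ref{three} is a form of the mirror property of dual pairs \cite{Lin,CKM}. First order smoothings of nodes are used to study theta series in \cite{CSB}, and for $k$-gonal curves in \cite{SB}. The relation between coverings and tensor powers of a vertex algebra is the subject of permutation orbifold theory; see \cite{Gui}. The use of leading terms to generate a $W$-algebra from fields of low weight appears for type $A$ in \cite{ALY}.

\section{Conformal blocks and coverings}
\subsection{Notation}
Let $\g$ be the Lie algebra of $G$, with Cartan subalgebra $\ft$, rank $r$, Coxeter number $h$, highest root $\theta$ and root lattice $Q$. The invariant form is normalized so that roots have square length $2$, and $\{x_a\}$ is an orthonormal basis of $\g$. We write $x_m=x\otimes s^m$ in the affine Lie algebra. Let $P_k$ be the set of dominant weights of level at most $k$, and $H_k(\mu)$ the integrable module of level $k$ and highest weight $\mu$. Then $H_k=H_k(0)$ is a vertex algebra, with vacuum vector $\vac$. We identify $P_1$ with $Q^*/Q$; its nonzero elements are the minuscule weights. For a graded space $M=\bigoplus M_m$ we put $\widehat M=\prod M_m$.

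Let $Y$ be a nodal curve with smooth marked points $y_i$, at least one on each component, and local coordinates at them. A \emph{block} of level $k$ with labels $\mu_i$ is a linear form on $\bigotimes H_k(\mu_i)$ which is invariant under $\g\otimes\mathcal O(Y\setminus\{y_i\})$. The labels are zero unless we say otherwise. The standard facts (B1)--(B5) and (W1)--(W4) used below are stated in the appendix.

\subsection{Pull-backs}
Fix $n=2g-2$ distinct points $z_1,\dots,z_n$ of $X$, with local coordinates. By (B1), $V_k(X)$ is the space of blocks on $H_k^{\otimes n}$. Put
$$U=H_1^{\otimes k}.$$
Under the diagonal action, the vacuum vector of $U$ generates a copy of $H_k$.

A \emph{marked covering} is a covering $\pi:Y\to X$ of degree $k$, unramified over the $z_i$, with a numbering of each fibre $\pi^{-1}(z_i)$. A level one block on $Y$ is then a form on $U^{\otimes n}$. The map $E\mapsto\pi^*E$ lifts to the diagonal map of affine Grassmannians $\operatorname{Gr}^n\to\operatorname{Gr}^{kn}$. Hence it pulls $\mathcal L$ back to $\mathcal L^k$, and $(\dagger)$ is the restriction of forms from $U^{\otimes n}$ to $H_k^{\otimes n}$.

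\subsection{Coset algebras}
For $\ell\geq1$, let $\V^\ell$ be the universal vacuum module of level $\ell$, whose simple quotient is $H_\ell$. Consider the vertex algebras
$$\W_\ell=(\V^\ell\otimes H_1)^{\g[s]},\qquad W_\ell=(H_\ell\otimes H_1)^{\g[s]}.$$
We have $H_{\ell+1}\otimes W_\ell\subset H_\ell\otimes H_1$. For $\ell<k$ we place $H_\ell$ diagonally in the first $\ell$ factors of $U$, and $H_1$ in the next factor. This gives
\begin{equation}\label{chain}
H_k\otimes W_{k-1}\otimes\dots\otimes W_1\subset U.
\end{equation}

\subsection{Two-point functions}
Put $t=\ell+h$. Let $\Delta=\frac12\sum x_a^2$ be half the Casimir element. It acts on the irreducible representation of highest weight $\nu$ by $c_\nu=\frac12(\nu,\nu)+(\nu,\rho)$.

\begin{lemma}\label{two}
Let $E$ be a minuscule representation and $\ell\geq1$, or let $\g$ be of type $E_8$, $E=\g$ and $\ell\geq2$. There are $G$-maps $F_m:E\otimes E^*\to\V^\ell_m$, zero for $m<0$, such that $F_0$ is the canonical pairing and
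\begin{equation}\label{whit}
x_jF_m=F_{m-j}\circ(x\otimes1)\qquad(x\in\g,\ j\geq1).
\end{equation}
They satisfy
\begin{equation}\label{kz}
F_m\circ(mt-\Delta)=\sum_{j\geq1}\sum_a x_{a,-j}F_{m-j}\circ(x_a\otimes1).
\end{equation}
Their images in $H_\ell$ form the only system of maps to $H_\ell$ with this $F_0$ which satisfies \eqref{whit}.
\end{lemma}
\begin{proof}
Equation \eqref{whit} and $G$-equivariance say that $F=\sum F_m$ is a $\g[s]$-map to $\widehat{\V}^\ell$, where $E$ and $E^*$ are evaluation modules at $s=1$ and $s=0$. Equation \eqref{kz} follows from the Sugawara formula $tL_0=\Delta+\sum_{j\geq1}\sum_a x_{a,-j}x_{a,j}$.

If the level is irrational then $\V^\ell$ is simple, so $\widehat\V^\ell$ is coinduced from the trivial $\g$-module to $\g[s]$. Hence $F$ exists at such levels.

Suppose that $\nu$ occurs both in $E\otimes E^*$ and in $\V^\ell_m$, with $m\geq1$. Then $\nu$ is a sum of at most $m$ roots. Thus $(\nu,\rho)\leq m(h-1)$ and $(\nu,\nu)\leq m(\nu,\theta)$. Moreover $(\nu,\theta)\leq2$ in the minuscule case and $(\nu,\theta)\leq4$ in the other case. At the given level we therefore have
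\begin{equation}\label{nonres}
c_\nu<mt .
\end{equation}
So \eqref{kz} determines $F_m$ as a rational function of the level which is regular at $\ell$, and we may specialize.

For uniqueness, the first nonzero term of the difference of two solutions would give a vector of positive degree in $H_\ell$ killed by all $x_j$, $j\geq1$. There is no such vector.
\end{proof}

\section{Outline of the argument}\label{outline}
We first define some vectors in $U$. A superscript $(i)$ refers to the $i$th factor. Put $S_{ij}=\sum_a x_{a,-1}^{(i)}x_{a,-1}^{(j)}\vac$, and for $i\neq j$
$$\omega_{ij}=\frac{S_{ii}+S_{jj}}{2(h+1)}-S_{ij}.$$
The commutation relations give
\begin{equation}\label{omega}
x_1^{(i)}\omega_{ij}=-x_1^{(j)}\omega_{ij}=(x^{(i)}_{-1}-x^{(j)}_{-1})\vac,\qquad x^{(i)}_m\omega_{ij}=x^{(j)}_m\omega_{ij}=0\quad(m\geq2).
\end{equation}
For a minuscule representation $E$, let $\phi^E(\zeta)=\sum F_m\zeta^m$ be the series of Lemma \ref{two} at level one, with values in $H_1$. With dual bases $\{e_a\}$, $\{e^a\}$ of $E$, $E^*$, put
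$$\xi^E_{ij}(\zeta)=\sum_{a,b}\phi^E(\zeta)(e_a\otimes e^b)^{(i)}\otimes\phi^{E^*}(\zeta)(e^a\otimes e_b)^{(j)}\in U[[\zeta]].$$
Let $\A\subset U$ be the vertex subalgebra generated by all the $\omega_{ij}$ and all the coefficients of the $\xi_{ij}^E(\zeta)$.

Let $\K\subset U^{\otimes n}$ be the common kernel of the level one blocks of all simple marked coverings. The theorem rests on three propositions.

\begin{proposition}\label{glue}
\begin{enumerate}
\item[(a)] If $\Psi_1,\dots,\Psi_k$ are level one blocks on $X$, then $\Psi_1\otimes\dots\otimes\Psi_k$ vanishes on $\K$.
\item[(b)] The modes of every element of $\A$, acting on any one of the $n$ factors, preserve $\K$.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{gen}
The algebra $\A$ contains $W_1,\dots,W_{k-1}$.
\end{proposition}

\begin{proposition}\label{raise}
Let $\ell\geq1$. The forms $v\mapsto(\Psi\otimes\Psi')(v\otimes w)$ on $H_{\ell+1}^{\otimes n}$, where $\Psi\in V_\ell(X)$, $\Psi'\in V_1(X)$ and $w\in W_\ell^{\otimes n}$, span $V_{\ell+1}(X)$.
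\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
Let $v\in H_k^{\otimes n}$ be killed by all pull-backs from simple coverings, so that $v\in\K$. By \eqref{chain} and Propositions \ref{glue}(b) and \ref{gen}, $\K$ contains $v\otimes w_{k-1}\otimes\dots\otimes w_1$ for all $w_\ell\in W_\ell^{\otimes n}$. Proposition \ref{glue}(a) gives
$$(\Psi_1\otimes\dots\otimes\Psi_k)(v\otimes w_{k-1}\otimes\dots\otimes w_1)=0 .$$
Applying Proposition \ref{raise} for $\ell=1,\dots,k-1$ in turn, we see that these forms in $v$ span $V_k(X)$. Thus the pull-backs have the same annihilator as the finite dimensional space $V_k(X)$, and so they span it.

Let $\Sigma_b$ be the span of the pull-backs from simple coverings with $b$ branch points. Lemma \ref{smooth} below, with one pair of points, shows that $\Sigma_b\subset\Sigma_{b+2}$. Hence $\Sigma_b=V_k(X)$ for large even $b$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{e8}]
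For even $b\geq2k$ the Hurwitz space of simple coverings of $X$ is irreducible \cite{GHS}. By (B2) the lines $V_1(Y)$ form a line bundle on it (at least after an \'etale base change), and $(\dagger)$ is algebraic in $\pi$. So linear independence is an open condition on $(\pi_1,\dots,\pi_N)$. It is non-empty by the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{sd}]
By \cite{BNR}, $V_1(Y)$ is spanned by the $\Theta_M$, for line bundles $M$ on $Y$ with $\chi(M)=0$. The projection formula gives $\pi^*\Theta_M=\Theta_{\pi_*M}$. If this section is nonzero, then $E\otimes\pi_*M$ has no cohomology for some $E$, and this forces $\pi_*M$ to be semi-stable.
\end{proof}

\section{Gluing the sheets of a covering}
Let $Y\to X$ be a marked covering, smooth but possibly disconnected. Choose finitely many points of $X$, different from the $z_i$ and from the branch points. Over each of them identify two distinct points of $Y$, and call the resulting nodal curve $Y_0$.

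Over a small disc with coordinate $s$, two glued sheets form the curve $w^2=s^2$. Replace it by
$$w^2=s^2-4\epsilon .$$
Near the boundary of the disc this is still a trivial double covering. We thus obtain a flat family of marked coverings $Y_\epsilon\to X$, smooth for small $\epsilon\neq0$. Each node contributes two new simple branch points. It follows that $Y_\epsilon$ is simple if $Y$ is simple, and also if $Y$ is the trivial covering and $Y_0$ is connected.

\begin{lemma}\label{smooth}
Suppose that $u\in U^{\otimes n}$ is killed by the level one blocks of $Y_\epsilon$ for all small $\epsilon\neq0$. Then $u$ is zero in the sheaf of coinvariants of the family. In particular it is killed by the blocks of $Y_0$ and by those of $Y$.
\end{lemma}
\begin{proof}
The sheaf is locally free by (B2). A block of $Y$ is a block of $Y_0$, because $Y_0$ has fewer functions.
\end{proof}

Applied to the trivial covering, this proves Proposition \ref{glue}(a).

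\begin{proof}[Proof of Proposition \ref{glue}(b)]
By the Borcherds identity, the vectors whose modes preserve $\K$ form a vertex subalgebra of $U$. So it suffices to treat a generator $a$ of $\A$, acting say on the first factor.

Let $u\in\K$, and let $\Psi$ be a block of a simple marked covering $Y$. For $z\neq z_1$ near $z_1$ the sheets over $z$ are numbered. By (B1), $\Psi$ extends to a block $\Psi_z$ on $U^{\otimes n}\otimes U$, with the last factor placed over $z$. By (B5), the Laurent expansion of $\Psi_z(u\otimes a)$ at $z_1$ has coefficients $\Psi(a_{(m)}u)$. It is therefore enough to show that
$$\Psi_z(u\otimes a)=0.$$
Let $s$ be the translated coordinate centred at $z$, and let $y,y'$ be the points over $z$ on sheets $i$ and $j$.

\emph{The vector $\omega_{ij}$.} Glue $y$ to $y'$, and work modulo $\epsilon^2$. Away from the node the family is then trivial. Near the node a function has the form $f=f_0(s)+f_1(s)w$, where $w=s-2\epsilon/s$ on sheet $i$ and $w=-(s-2\epsilon/s)$ on sheet $j$. So a function on the family, with poles only at the marked points, is a meromorphic function on $Y$ with values in $\C[\epsilon]/(\epsilon^2)$.

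Put $D_m=x_m^{(i)}-x^{(j)}_m$. On these two sheets, $x\otimes s^m$ acts as $x_m^{(i)}+x_m^{(j)}$, and $x\otimes s^mw$ acts as $D_{m+1}-2\epsilon D_{m-1}$. By \eqref{omega}, both operators kill $\vac+\epsilon\omega_{ij}$ for all $m\geq0$. Hence $\Psi_z(\,\cdot\otimes(\vac+\epsilon\omega_{ij}))$ is a form on the coinvariants of the family modulo $\epsilon^2$. It kills $u$ by Lemma \ref{smooth}. The coefficient of $\epsilon$ gives $\Psi_z(u\otimes\omega_{ij})=0$.

\emph{The series $\xi^E_{ij}$.} Let $S$ be a small punctured affine neighbourhood of $(y,y')$ in $Y\times_XY$. For $(q,q')\in S$, glue $y$ to $y'$ and $q$ to $q'$. This is an algebraic family of nodal curves. By Lemma \ref{smooth}, $u$ vanishes in the coinvariants of each fibre. By (B2) it is therefore an $\mathcal O(S)$-linear combination of vectors $(x\otimes f)u'$, where
$$f\in\mathcal O(S)\otimes\mathcal O\bigl(Y\setminus\pi^{-1}\{z_i\}\bigr),\qquad f(y)=f(y'),\quad f(q)=f(q').$$
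Expand the coefficients in the parameter $\zeta=s(q)$. By \eqref{whit}, the operator $x\otimes f$ on sheet $i$ takes $\phi^E(\zeta)(e\otimes e')$ to
$$\phi^E(\zeta)\bigl(f(q)\,xe\otimes e'+f(y)\,e\otimes xe'\bigr),$$
and similarly on sheet $j$. As $\sum e_a\otimes e^a$ is invariant, $x\otimes f$ kills $\xi_{ij}^E(\zeta)$. The invariance of $\Psi_z$ now gives $\Psi_z(u\otimes\xi^E_{ij}(\zeta))=0$ in $\C((\zeta))$.
\end{proof}

\section{Generators of the coset algebras}
In this section we prove Proposition \ref{gen}. Fix $\ell<k$, and let $\W'\subset\W_\ell$ be the preimage of $\A$. It is a graded vertex subalgebra. By (W1), it suffices to show that $\W'=\W_\ell$.

\subsection{Weight two}
\begin{lemma}\label{wt2}
Every $\g[s]$-invariant vector of weight two in $U$ lies in $\A$. The orthogonal projection $\Pi:H_1^{\otimes\ell}\to H_\ell$, applied to the first $\ell$ factors of $U$, preserves $\A$.
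\end{lemma}
\begin{proof}
The $G$-invariants of weight two are spanned by the $S_{ij}$. After subtracting multiples of the $\omega_{ij}$ we are left with a vector $\sum c_iS_{ii}$. The diagonal $x_1$ takes it to $2(h+1)\sum c_ix^{(i)}_{-1}\vac$, so it is invariant only if it is zero. This proves the first assertion. In particular the conformal vectors of the $W_j$ lie in $\A$, and their zero modes $L_0^{W_j}$ preserve $\A$.

These zero modes are commuting non-negative Hermitian operators. By unitarity, a vector of $H_j\otimes H_1$ killed by $L_0^{W_j}$ is killed by $L_{-1}^{W_j}$. It therefore generates a vacuum module of $W_j$, and by (W2) it lies in $H_{j+1}$. By induction, the common kernel of $L_0^{W_1},\dots,L_0^{W_{\ell-1}}$ on $H_1^{\otimes\ell}$ is $H_\ell$. So in each degree $\Pi$ is a polynomial in these operators.
\end{proof}

This already settles the case $G=E_8$, $\ell=1$. There $W_1$ is unitary of central charge $1/2$. The only irreducible unitary Virasoro module of this charge with integral weights is the vacuum module, so $W_1$ is generated by its conformal vector. We exclude this case from now on.

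\subsection{Symbols}
Let $R=\C[\g]^G$, identified with the ring of Weyl group invariants on $\ft$, and let $R_+$ be its ideal of positive degree. Call an invariant \emph{indecomposable} if it is not in $R_+^2$. By (W3) there is a graded surjection $\sigma:\W_\ell\to R$ with kernel $C_2(\W_\ell)=\operatorname{Span}\{a_{(-2)}b\}$, and $\sigma(a_{(-1)}b)=\sigma(a)\sigma(b)$. It is enough to show that $\sigma(\W')=R$.

For homogeneous $a,b$ we also have
\begin{equation}\label{grad}
\sigma(a_{(1)}b)=c\,(d\sigma(a),d\sigma(b)),\qquad c\neq0.
\end{equation}
To see this, compute in the Heisenberg algebra of (W3). There $\sigma$ retains the monomials whose number of factors equals their weight. In Wick's formula, each term of $a_{(1)}b$ has at least one contraction, and each contraction removes two factors. Since the weight drops by two, only single contractions between $\sigma(a)$ and $\sigma(b)$ contribute. This is \eqref{grad}.

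The degrees of the basic invariants in type $E$ are
$$2,5,6,8,9,12;\qquad 2,6,8,10,12,14,18;\qquad 2,8,12,14,18,20,24,30.$$
In each list, the later degrees arise from the second and third by repeated use of the operation $(d,d')\mapsto d+d'-2$. Degree two is covered by Lemma \ref{wt2}. By \eqref{grad} and (W4), in type $E$ it therefore suffices to find indecomposable elements of $\sigma(\W')$ of degrees
\begin{equation}\label{degrees}
5,\,6\quad(E_6),\qquad 6,\,8\quad(E_7),\qquad 8,\,12\quad(E_8).
\end{equation}

We detect indecomposability with a second symbol, which is easier to compute. Define $\tau:\V^\ell\to\C[\g]$, as a function of $p\in\g$, by
$$\tau(\vac)=1,\qquad\tau(x_{-1}v)=(p,x)\tau(v),\qquad\tau(x_{-j}v)=0\quad(j\geq2).$$
This is the quotient map by $C_2(\V^\ell)$. Tensor it with the projection of $H_1$ onto the vacuum line, and restrict to $\W_\ell$. We get a graded map $\tau:\W_\ell\to R$ which is multiplicative and kills $C_2(\W_\ell)$. So $\tau$ is $\sigma$ followed by a graded ring endomorphism of $R$. Hence \emph{if some $\tau(w_i)$ are linearly independent modulo $R_+^2$, then so are the $\sigma(w_i)$.}

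For $F$ as in Lemma \ref{two}, define $A_m=A_m(p)\in\End(E)$ by $\tau F_m(e\otimes e')=e'(A_me)$. Write $P$ for the action of $p$ on $E$. Then \eqref{kz} becomes
\begin{equation}\label{rec}
A_0=1,\qquad(mt-\Delta)A_m=A_{m-1}P.
\end{equation}
Here $\Delta$ acts on the representation $\End(E)$, and is self-adjoint for the trace form.

\subsection{Minuscule representations}
Let $E$ be minuscule, and put
$$\Xi=\sum_{a,b}F(e_a\otimes e^b)\otimes\phi^{E^*}(1)(e^a\otimes e_b),$$
in the completion of $\V^\ell\otimes H_1$. It is $\g[s]$-invariant, so its homogeneous components $\Xi_d$ lie in $\W_\ell$. By the uniqueness in Lemma \ref{two}, the image of $F$ in $\widehat H_\ell$ is $\Pi\circ\phi^E(1)^{(1)}$. Thus $\Xi$ maps to $\Pi\,\xi^E_{1,\ell+1}(1)$, and $\Xi_d\in\W'$. Its symbol is
$$\tau(\Xi_d)=\tr A_d .$$

Let $C$ be the graded algebra of $G$-equivariant polynomial maps $\g\to\End(E)$. By \eqref{nonres}, the eigenvalues of $\Delta$ on $C_m$ are less than $mt$ for $m\geq1$.

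\begin{lemma}\label{peel}
Let $d\geq2$. Suppose that for $1\leq j\leq d/2$ the element $P^j$ is congruent modulo $R_+C$ to some $B_j\in C_j$ lying in an eigenspace of $\Delta$. Then $\tr A_d$ is a nonzero multiple of $\tr P^d$ modulo $R_+^2$.
\end{lemma}
\begin{proof}
Write $\Delta B_j=c_jB_j$ with $c_j<jt$, and put $B_0=1$, $c_0=0$. Since $\Delta$ preserves $R_+C$, induction with \eqref{rec} shows that $A_j$ is a nonzero multiple of $P^j$ modulo $R_+C$ for $j\leq d/2$. For $0\leq j<d/2$ and $m=d-j$, we have modulo $R_+^2$
$$(mt-c_j)\tr(A_mP^j)\equiv(mt-c_j)\tr(A_mB_j)=\tr(A_{m-1}PB_j)\equiv\tr(A_{m-1}P^{j+1}).$$
Here $mt-c_j>0$. Use this to lower $m$ from $d$ to $\lfloor d/2\rfloor$, and then apply the first observation.
\end{proof}

The scalar component of $P^j$ lies in $R_+C$ for $j\geq1$. Its component in $\g\subset\End(E)$ is a multiple of the gradient of $\tr P^{j+1}$. With this in mind we go through the cases.

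\emph{Type $A_r$.} For the standard representation $\End(E)=\C\oplus\g$. The lemma applies for all $d$, and the $\tr P^d$ generate $R$.

\emph{Type $D_r$, $r\geq4$.} In the vector representation the odd powers of $P$ lie in $\g$. The even powers lie in $\Sym^2E$, which is the sum of $\C$ and an irreducible representation. So the lemma applies for all $d$, and gives the generators $\sum p_i^{2j}$.

For the remaining generator $p_1\cdots p_r$, take the half-spin representation with weights $\frac12(\varepsilon_1,\dots,\varepsilon_r)$, $\prod\varepsilon_i=1$. For $p\in\ft$ the matrices $A_m$ are diagonal, so they are functions of $\varepsilon$. On such functions $\Delta$ acts as $\sum_{\alpha>0}(1-s_\alpha)$, where $s_\alpha$ is the reflection in $\alpha$. It multiplies $\varepsilon_I=\prod_{i\in I}\varepsilon_i$ by $2|I|(r-|I|)$. By \eqref{rec} and induction, the coefficient of $\prod_{i\in I}p_i$ in $A_{|I|}$ is a positive multiple of $\varepsilon_I$. So the monomial $p_1\cdots p_r$ occurs in $\tr A_r$. Hence $\tr A_r$ is independent of the even power sums modulo $R_+^2$.

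\emph{Type $E_6$.} Here $\dim E=27$ and $\End(E)=\mathbf 1\oplus\mathbf{78}\oplus\mathbf{650}$. We have $\tr P^3=0$, and $\tr P^4$ is a multiple of $(p,p)^2$. So $P^2$ and $P^3$ are congruent to their components in $\mathbf{650}$, and the lemma applies for $d=5,6$.

\emph{Type $E_7$.} Here $\dim E=56$. The even powers of $P$ lie in $\mathbf 1\oplus\mathbf{1539}$, and the odd powers in $\mathbf{133}\oplus\mathbf{1463}$. Again $\tr P^4$ is a multiple of $(p,p)^2$, so $P^3$ is congruent to its component in $\mathbf{1463}$. The lemma applies for $d=6,8$.

In the last two cases the traces $\tr P^d$ in question are indecomposable by (W4). In view of \eqref{degrees}, Proposition \ref{gen} is proved for all types except $E_8$.

\subsection{The field for $E_8$}
Let $G=E_8$, $E=\g$ and $\ell\geq2$, so that $t\geq32$. Put $\kappa=\ell+2h=t+30$. Let $\mathbb M$ be the Weyl module of level $\ell$ induced from the adjoint representation, with lowest vectors $v_x$, $x\in\g$. The vector $\chi=\sum_a x_{a,-1}v_{x_a}$ satisfies $x_1\chi=\kappa v_x$, and it is killed by $x_0$ and by $x_j$ for $j\geq2$. Hence
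$$\Phi=\kappa\sum_a v_{x_a}\otimes x_{a,-1}\vac-\chi\otimes\vac\ \in\ \mathbb M\otimes H_1$$
is $\g[s]$-invariant.

Let $\mathfrak G$ be the usual central extension of $\g\otimes\C[s,s^{-1},(s-1)^{-1}]$. It acts on $\mathbb M\otimes\mathbb M$ by expansion at $1$ and $0$, and on $\widehat\V^\ell$ by expansion at $\infty$. By the Poincar\'e--Birkhoff--Witt theorem, $\mathbb M\otimes\mathbb M$ is induced from the $\g[s]$-module $\g\otimes\g$. So $F$ extends uniquely to a $\mathfrak G$-map $F:\mathbb M\otimes\mathbb M\to\widehat\V^\ell$. In any tensor power of $H_1$, the map $\mathcal Y(a\otimes b)=\sum_m a_{(m)}b$ is also a $\mathfrak G$-map. Therefore
$$\Xi=(F\otimes\mathcal Y)(\Phi\otimes\Phi)$$
is $\g[s]$-invariant, and its components $\Xi_d$ lie in $\W_\ell$.

They lie in $\W'$. Indeed, the vectors $(x^{(1)}_{-1}-x_{-1}^{(2)})\vac$ are killed by the diagonal $x_j$, $j\geq1$, so they define a homomorphism $\iota:\mathbb M\to H_1^{\otimes\ell}$. The vector $\Phi'=(\iota\otimes1)\Phi$ is invariant of weight two, so $\Phi'\in\A$. By the uniqueness in Lemma \ref{two}, the $\mathfrak G$-map $\Pi\circ\mathcal Y\circ(\iota\otimes\iota)$ is twice the image of $F$. So $\Xi$ maps to $\frac12\Pi\,\mathcal Y(\Phi'\otimes\Phi')$, whose components are in $\A$ by Lemma \ref{wt2}.

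To find the symbols, write $\langle v,v'\rangle=\tau F(v\otimes v')$, a formal power series in $p$. Equivariance under $x\otimes(s-1)^{-1}$ and $x\otimes s^{-1}$ gives
\begin{align*}
\langle x_{-1}v,v'\rangle&=(p,x)\langle v,v'\rangle+\textstyle\sum_{j\geq0}\langle v,x_jv'\rangle,\\
\langle v,x_{-1}v'\rangle&=(p,x)\langle v,v'\rangle-\textstyle\sum_{j\geq0}(-1)^j\langle x_jv,v'\rangle .
\end{align*}
With $A=\sum A_m$ we get $\langle\chi,\chi\rangle=(Ap,p)+\tr(AP)+\kappa\tr A$. Since $\tau(\Xi)=\kappa^2\tr A+\langle\chi,\chi\rangle$, it follows that
\begin{equation}\label{symb}
\tau(\Xi_d)=(A_{d-2}\,p,p)+\tr(A_{d-1}P)+\kappa(\kappa+1)\tr A_d .
\end{equation}

\subsection{The calculation for $E_8$}
By \eqref{degrees}, the next lemma completes the proof of Proposition \ref{gen}.

\begin{lemma}
The invariants $\tau(\Xi_8)$ and $\tau(\Xi_{12})$ are indecomposable.
\end{lemma}
\begin{proof}
In degrees $8$ and $12$ every element of $R_+^2$ is divisible by $(p,p)$. So it suffices to find a nonzero value at some $p\in\ft$ with $(p,p)=0$. Assume from now on that $p$ is such a vector. We write $\sim$ for equality up to a positive factor which depends only on $t$ and the degrees.

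We have $\Delta=60-\Omega$, where $\Omega(B)=\sum_a\ad x_a\,B\,\ad x_a$. Recall that
$$\Lambda^2\g=\mathbf{248}\oplus\mathbf{30380},\qquad\Sym^2\g=\mathbf 1\oplus\mathbf{3875}\oplus\mathbf{27000}.$$
On these summands $\Omega$ acts by $30,\,0$ and by $60,\,12,\,-2$. In particular
\begin{equation}\label{quad}
(y+\Omega)(y+10-\Omega)=(y+12)(y-2)
\end{equation}
on symmetric traceless operators, for every scalar $y$.

\emph{Step 1: the action of $\Omega$.} Let $Z(x)=(p,x)p$. This operator is symmetric and traceless, with $ZP=PZ=0$ and $\Omega Z=P^2$. Hence \eqref{quad} gives $\Omega P^2=10P^2+24Z$. The invariants $\tr P^4$ and $\tr P^6$ are multiples of $(p,p)^2$ and $(p,p)^3$, so their gradients vanish at $p$. Therefore $\Omega P^3=\Omega P^5=0$.

For even $j>0$ define an operator on $\ft$ by $T_j(v)=\sum_\alpha\alpha(p)^j\alpha(v)\alpha$. Using a Chevalley basis, one finds that $\Omega P^j$ acts on $\ft$ by $T_j$, and on the root space $\g_\beta$ by
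\begin{equation}\label{hess}
2\beta(p)^j+\sum_{(\alpha,\beta)=1}\alpha(p)^j=-2\beta(p)^j+\tfrac12(T_j\beta,\beta).
\end{equation}
Now $T_4$ is a multiple of the Hessian of $(p,p)^3$, so it vanishes. Thus $\Omega P^4=-2P^4$.

\emph{Step 2: the first terms.} We have $A_1=P/(t-30)$. By \eqref{rec} and \eqref{quad}, $A_2\sim(2t-60)P^2-24Z$. Step 1 now gives $A_j\sim P^j$ for $j=3,4,5$. Using \eqref{quad} once more,
$$A_6\sim(6t-50-\Omega)P^6 .$$

\emph{Step 3: reduction of \eqref{symb}.} Let $d=8$ or $12$, and put $y=(d-2)t-60$ and $a=\tr(A_{d-2}Z)$. Pairing \eqref{rec} for $m=d-2$ with $Z$ and with $P^2$ gives
$$\tr(A_{d-2}P^2)=-ya,\qquad\tr(A_{d-3}P^3)=-(y+12)(y-2)a .$$
Pairing \eqref{rec} for $m=d$ with $1$, and for $m=d-1$ with $P$, gives
$$dt\,\tr A_d=\tr(A_{d-1}P),\qquad(y+\kappa)\tr(A_{d-1}P)=\tr(A_{d-2}P^2).$$
Since $dt=y+2\kappa$, equation \eqref{symb} becomes
$$\tau(\Xi_d)=a-\frac{y\bigl(y+2\kappa+\kappa(\kappa+1)\bigr)}{(y+\kappa)(y+2\kappa)}\,a=-\frac{\kappa^2(y-2)}{(y+\kappa)(y+2\kappa)}\,a\ \sim\ \tr(A_{d-3}P^3).$$

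\emph{Step 4: degree $8$.} By Steps 2 and 3, $\tau(\Xi_8)\sim\tr P^8$. At $p=(1,\sqrt{-1},0,\dots,0)$, in the standard coordinates, this trace is $4\cdot16+48+128/16=120$.

\emph{Step 5: degree $12$.} By Step 1 and \eqref{rec},
$$\tau(\Xi_{12})\sim\tr(A_9P^3)\sim\tr(A_8P^4)\sim\tr(A_7P^5)\sim\tr(A_6P^6).$$
By Step 2 and \eqref{hess}, this is a positive multiple of
\begin{equation}\label{last}
(6t-48)\tr P^{12}-\tfrac12\tr(T_6^2).
\end{equation}
Take the subsystem $A_2\times E_6$, and $p=(1,\omega,\omega^2)$ in the plane of $A_2$, where $\omega$ is a primitive cube root of unity. Then $\alpha(p)^6$ equals $-27$ on the six roots of $A_2$, zero on the $72$ roots of $E_6$, and $1$ on the other $162$ roots. So $\tr P^{12}=162+6\cdot27^2=4536$.

The operator $T_6$ commutes with the Weyl group of $A_2\times E_6$, so it is a scalar on each of the two summands of $\ft$. Its traces on them are $162\cdot\frac23-27\cdot12=-216$ and $162\cdot\frac43=216$. The scalars are thus $-108$ and $36$, and $\tr(T_6^2)=31104$. So \eqref{last} equals $4536(6t-48)-15552$, which is positive.
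\end{proof}

\section{Proof of Proposition \ref{raise}}
In this section $k=\ell+1$ and $W=W_\ell$. We use the decomposition (W2),
$$H_\ell\otimes H_1(\gamma)=\bigoplus_{\mu\in P_k\cap\gamma}H_k(\mu)\otimes W(\mu).$$

\subsection{Three points on the line}
Let $\mu_1,\mu_2,\mu_3\in P_k$ have classes $\gamma_i\in Q^*/Q$ with sum zero. On $\mathbb P^1$ with three marked points there is, up to scalars, one block of level $\ell$ with zero labels, and one block of level one with labels $\gamma_i$. Let $\Psi$ be their product.

\begin{lemma}\label{three}
The forms $\Psi(\,\cdot\otimes w_1\otimes w_2\otimes w_3)$, with $w_i\in W(\mu_i)$, span the blocks of level $k$ with labels $\mu_1,\mu_2,\mu_3$.
\end{lemma}
\begin{proof}
Embed $Q$ primitively in a positive definite even unimodular lattice $\Lambda$; one can take $E_8$, or $D_{8m}^+$ with $m$ large. Let $Q'$ be the orthogonal complement. The lattice vertex algebra of $\Lambda$ is $\bigoplus_\gamma H_1(\gamma)\otimes L_\gamma$, where the $L_\gamma$ are the simple modules of the lattice algebra $L_0$ of $Q'$. Its tensor product with $H_\ell$ is a simple self-dual vertex algebra
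$$B=\bigoplus_{\mu\in P_k}B_\mu,\qquad B_\mu=H_k(\mu)\otimes N_\mu,\qquad N_\mu=W(\mu)\otimes L_{\mu+Q}.$$
By (W2), $N_0$ is strongly rational, and the $N_\mu$ are pairwise non-isomorphic simple modules.

The module categories $\mathcal C$ of $H_k$ and $\mathcal D$ of $N_0$ are rigid and semisimple \cite{Hu}. The vertex operator makes $B$ an associative algebra in $\mathcal C\boxtimes\mathcal D$, with unit object $B_0$ \cite{HKL,CKM}. As $B$ is self-dual, the component $B_\mu B_{\mu^*}\to B_0$ of the product is nonzero. So $N_{\mu^*}$ is dual to $N_\mu$, and this component is a product of evaluation maps. Note also that
\begin{equation}\label{unit}
\text{every morphism from $M\boxtimes\mathbf 1$ or $\mathbf 1\boxtimes N$ to $B$ has image in $B_0$.}
\end{equation}

Write $M_i=H_k(\mu_i)$ and $N_i=N_{\mu_i}$, and denote tensor products by juxtaposition. The triple product followed by the projection to $B_0$ is an element
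$$T\in\Hom(M_1M_2M_3,\mathbf 1)\otimes\Hom(N_1N_2N_3,\mathbf 1).$$
The first factor is the space of level $k$ blocks. The element $T$ is the three-point function of $B$, which is $\Psi$ times a form on the $L_{\gamma_i}$. So if the lemma fails, there is a nonzero $f:\mathbf 1\to M_1M_2M_3$ with $T\circ(f\boxtimes1)=0$. By \eqref{unit}, the triple product itself then vanishes on the image of $f\boxtimes1$.

Let $c:\mathbf 1\to N_1N_2N_3N_3^*N_2^*N_1^*$ be the nested coevaluation. By associativity the composite
$$M_3^*M_2^*M_1^*\boxtimes\mathbf 1\xrightarrow{(f\otimes1)\boxtimes c}B_{\mu_1}B_{\mu_2}B_{\mu_3}B_{\mu_3^*}B_{\mu_2^*}B_{\mu_1^*}\longrightarrow B$$
is zero. Now compute it by multiplying from the middle outwards. At each step we meet a map $M_iM_i^*\boxtimes\mathbf 1\to B$. By \eqref{unit} it is the evaluation map of $M_i$, multiplied by the scalar $\mathbf 1\to N_iN_i^*\to\mathbf 1$. That scalar is nonzero, since $\mathbf 1$ occurs exactly once in $N_iN_i^*$. So the composite is a nonzero multiple of the transpose of $f$. This is a contradiction.
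\end{proof}

\subsection{Degeneration of the curve}
Choose a connected trivalent graph with $n=2g-2$ vertices. For each vertex take a copy of $\mathbb P^1$, with a marked point at $\infty$ and three finite points indexed by the adjacent half-edges $e$. Use the standard coordinates at all four points. Gluing along the edges gives a stable $n$-pointed curve of genus $g$. Let $\mathcal X$ be its smoothing over $\C[[q]]$, as in (B3). We shall prove Proposition \ref{raise} for the generic fibre of $\mathcal X$.

A labelling $\mu=(\mu_e)$ of the half-edges by $P_k$ is required to give dual weights to the two halves of each edge. Let $\{\beta_{\mu,i}\}_i$ be a basis of the level $k$ blocks with these labels on the normalization. There are none unless the classes $\gamma_e$ of the $\mu_e$ add up to zero at each vertex. Fix such a system of classes $\gamma$, and let $\mu$ range over the labellings in it.

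Let $\Psi$ be the product, over all vertices, of the level $\ell$ block with zero labels and the level one block with labels $\gamma_e$. Restrict it to $H_k\otimes W$ at the marked points, and to $H_k(\mu_e)\otimes W(\mu_e)$ at the half-edges. The result has the form
$$\sum_i\beta_{\mu,i}\otimes f_{\mu,i},$$
where the $f_{\mu,i}$ are forms on $W^{\otimes n}\otimes\bigotimes_eW(\mu_e)$. By Lemma \ref{three} at each vertex, for fixed $\mu$ the forms $f_{\mu,i}(\vac\otimes\,\cdot\,)$ are linearly independent.

The pairings of (B3) are compatible with the diagonal action. So for each class $\gamma_e$ the sewing elements decompose as
$$\delta_{\ell,0}(q)\otimes\delta_{1,\gamma_e}(q)=\sum_{\nu\in P_k\cap\gamma_e}\delta_{k,\nu}(q)\otimes\eta_\nu(q),\qquad0\neq\eta_\nu(q)\in\bigl(W(\nu)\otimes W(\nu^*)\bigr)[[q]].$$
For a labelling $\mu$, let $q^{d_\mu}\eta^0_\mu$ be the leading term of the product of the $\eta_{\mu_e}(q)$ over the edges. Denoting sewn blocks by a tilde, we obtain
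\begin{equation}\label{sew}
\widetilde\Psi(v\otimes w)=\sum_{\mu,i}q^{d_\mu}\bigl(f_{\mu,i}(w\otimes\eta^0_\mu)+O(q)\bigr)\,\widetilde\beta_{\mu,i}(v)
\end{equation}
for $v\in H_k^{\otimes n}$ and $w\in W^{\otimes n}$. The coefficients here do not depend on $v$.

\begin{lemma}\label{indep}
The forms $w\mapsto f_{\mu,i}(w\otimes\eta^0_\mu)$ on $W^{\otimes n}$, for all $\mu$ in $\gamma$ and all $i$, are linearly independent.
\end{lemma}
\begin{proof}
Take a relation with coefficients $c_{\mu,i}$. By propagation of vacua there are $v_\mu\in\bigotimes_eH_k(\mu_e)$ with $\beta_{\mu,i}(\vac\otimes v_\mu)=c_{\mu,i}$. The relation says that $\sum_\mu v_\mu\otimes\eta^0_\mu$ lies in
$$\mathcal Z=\Bigl\{u\in\bigotimes\nolimits_e\bigl(H_\ell\otimes H_1(\gamma_e)\bigr):\ \Psi(w\otimes u)=0\text{ for all }w\in W^{\otimes n}\Bigr\}.$$

We claim that $\mathcal Z$ is stable under each mode $a_{(m)}$, $a\in W$, acting at any half-edge $e$. Let $s_e$ be the corresponding point of $\mathbb P^1$. Choose a rational function with poles only at $s_e$ and $\infty$, which agrees with $(s-s_e)^m$ to high order at $s_e$ and vanishes to high order at the other two finite points. The residue theorem (B5) gives $\Psi(w\otimes a_{(m)}u)=\Psi(w'\otimes u)$, where $w'$ is obtained from $w$ by modes of $W$ at $\infty$. This proves the claim.

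The spaces $\bigotimes_eW(\mu_e)$ are pairwise non-isomorphic simple modules for these operators. By the density theorem, $\mathcal Z$ contains $v_\mu\otimes\bigotimes_eW(\mu_e)$ for each $\mu$ separately. Taking $w=\vac$ gives $\sum_ic_{\mu,i}f_{\mu,i}(\vac\otimes\,\cdot\,)=0$. So all the $c_{\mu,i}$ vanish.
\end{proof}

By Lemma \ref{indep} we can choose finitely many $w$ so that the expressions in parentheses in \eqref{sew} form an invertible matrix over $\C[[q]]$. Hence each $\widetilde\beta_{\mu,i}$ is a $\C((q))$-linear combination of the forms $\widetilde\Psi(\,\cdot\otimes w)$. As $\gamma$ varies, the $\widetilde\beta_{\mu,i}$ form a basis of the level $k$ blocks, by (B3). This proves the proposition for the smooth pointed curve $\mathcal X_{\C((q))}$.

\subsection{Passage to every smooth curve}
A change of coordinate acts on $H_k\otimes W$ by a tensor product of automorphisms. So the span in Proposition \ref{raise} does not depend on the coordinates. Let $S$ be affine and \'etale over the moduli stack $\mathcal M_{g,n}$, with formal coordinates along the sections. The forms $(\Psi\otimes\Psi')(\,\cdot\otimes w)$ generate a coherent subsheaf $\mathcal S$ of the bundle $\mathcal V_k$ of level $k$ blocks.

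The sum of the Sugawara vectors of $H_\ell$ and $H_1$ is the sum of the conformal vectors of $H_k$ and $W$. So, with the notation of (B4),
$$\nabla_D\bigl((\Psi\otimes\Psi')(\,\cdot\otimes w)\bigr)=(\nabla_D\Psi\otimes\Psi'+\Psi\otimes\nabla_D\Psi')(\,\cdot\otimes w)+(\Psi\otimes\Psi')(\,\cdot\otimes T^W_Dw).$$
Thus $\mathcal S$ is stable under $\nabla_D$ for every vector field $D$. A coherent sheaf on a smooth complex variety to which all vector fields lift is locally free. Hence $\mathcal V_k/\mathcal S$ is locally free, and its rank is constant because $\mathcal M_{g,n}$ is connected. We have just seen that the rank is zero at a $\C((q))$-point. So it is zero everywhere. This proves Proposition \ref{raise}, and completes the proof of Theorem \ref{main}.\qed

\appendix
\section{Some results on conformal blocks and $W$-algebras}
\subsection{Conformal blocks}
\begin{enumerate}
\item[(B1)] Adding a marked point with label zero does not change the space of blocks; the isomorphism is evaluation on $\vac$ \cite{TUY}. For a connected smooth curve, pull-back to the product of the affine Grassmannians at the marked points identifies $V_k$ with the blocks of level $k$ \cite{BL,F1,KNR,LS}.

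\item[(B2)] In an algebraic or analytic family of pointed nodal curves, the coinvariants form a vector bundle of finite rank, compatibly with base change \cite{TUY}. The blocks form the dual bundle.

\item[(B3)] Grade $H_k(\mu)$ and $H_k(\mu^*)$ from zero. They have a graded perfect pairing with $(x_mv,v')+(v,x_{-m}v')=0$. Let $\delta_{k,\mu}(q)=\sum_d\delta_dq^d$, where $\delta_d$ is the tensor dual to the pairing in degree $d$. Smooth a nodal curve over $\C[[q]]$ by the equation $ss'=q$ at each node. Inserting $\delta_{k,\mu}(q)$ at the nodes turns a block on the normalization into a block on the smoothing. Bases on the normalization, for all labellings together, yield a basis over $\C[[q]]$ \cite[\S6]{TUY}.

\item[(B4)] In a family of smooth pointed curves, each vector field $D$ on the base lifts locally to an operator on blocks, $(\nabla_D\Psi)(v)=D(\Psi(v))-\Psi(T_Dv)$. Here $T_D$ is the Sugawara action of certain formal vector fields at the marked points, which do not depend on the level \cite[\S5]{TUY}. We write $T_D^W$ for the action of the same vector fields through the conformal vector of $W$.

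\item[(B5)] A block for the affine Lie algebra is a block for the vertex algebra $H_k$. Inserting $a\in H_k$ at a moving point gives a meromorphic correlation function, whose Laurent coefficients at a marked point are obtained by applying the modes $a_{(m)}$ there. The same holds for several moving points, and the residue theorem applies to these functions \cite[Chapters 9 and 10]{FBZ}.
\end{enumerate}

\subsection{$W$-algebras and invariants}
Here $\g$ is simply laced, $\ell\geq1$ and $t=\ell+h$.
\begin{enumerate}
\item[(W1)] The algebra $\W_\ell$ is the universal principal $W$-algebra of $\g$ at level $-h+t/(t+1)$. The natural map $\W_\ell\to W_\ell$ is surjective, and $W_\ell$ is the simple quotient \cite[Main Theorems 1 and 2, and \S2]{ACL}. Its conformal vector is a difference of Sugawara vectors, and acts unitarily on tensor products of integrable modules \cite{GKO}.

\item[(W2)] We have $H_\ell\otimes H_1(\gamma)=\bigoplus_{\mu\in P_{\ell+1}\cap\gamma}H_{\ell+1}(\mu)\otimes W_\ell(\mu)$, where $W_\ell(\mu)$ is the simple module with label $(0,\mu)$ \cite[Main Theorem 3]{ACL}. The algebra $W_\ell$ is strongly rational. Its simple modules are labelled by $P_\ell\times P_{\ell+1}$, modulo the simultaneous action of the centre of $G$ on the affine Dynkin diagram \cite{FKW,A1}. Since $0\in P_\ell$ has trivial stabilizer, the $W_\ell(\mu)$ are pairwise non-isomorphic.

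\item[(W3)] The Miura map embeds $\W_\ell$ in the Heisenberg vertex algebra $\Sym(s^{-1}\ft[s^{-1}])$ at a nonzero level. Let $\sigma$ be this embedding followed by the substitution $x_{-j}=0$ for $j\geq2$. Then $\W_\ell$ is freely generated by $r$ homogeneous fields, and $\sigma$ induces a ring isomorphism $\W_\ell/C_2(\W_\ell)\to R$; see \cite[Chapter 15]{FBZ} and \cite{A2}. In particular, homogeneous elements whose images generate $R$ generate $\W_\ell$.

\item[(W4)] Let $\g$ be of type $E$, and let $f,f'\in R$ be indecomposable of degrees $d,d'$. If $d+d'-2$ is the degree of a basic invariant, then $(df,df')$ is indecomposable. This goes back to Givental; see \cite[Theorem 1.5]{DPP}. For $E_6$ and $E_7$, the power sums of the weights of a minuscule representation, in the degrees of the basic invariants, generate $R$ \cite{Me}.
\end{enumerate}

\end{document}
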